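# Stable homotopy groups of spheres in the space of long embeddings of codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal K_n$, $n\ge4$, be the unknot component of the space of long embeddings $\mathbb R^{n-2}\to\mathbb R^n$. We prove that a wedge of spheres, with infinitely many spheres in every large dimension, maps to $\mathcal K_n$ and splits off its suspension spectrum. Hence each stable homotopy group of spheres is a direct summand, with infinite multiplicity, of all but finitely many homotopy groups of $\mathcal K_n$. The retraction is a fixed point index over the moduli space of planar graphs. It lifts configuration space integrals of every loop order to stable cohomotopy.

## Introduction

A long knot of codimension two is an embedding $\mathbb R^{n-2}\to\mathbb R^n$ that is linear off a compact set. We write $\mathcal K_n$ for the path component of the linear embedding. Embedding calculus does not compute this space, and in high degrees our knowledge of it comes from explicit cycles and explicit invariants.

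Configuration space integrals provide such invariants. They go back to Kontsevich [Kon2], and in codimension two to Bott [Bot] and Cattaneo and Rossi [CR]. Sakai and Watanabe [SW] treated graphs with one loop. Yoshioka [Yos1] used two loops to find a rationally essential $(n-3)$-sphere in $\mathcal K_n$ for odd $n\ge5$, and later treated three loops [Yos2]. Irikura [Iri] proved that, for odd $n\ge5$, infinitely many homotopy groups have infinite rank. Budney and Gabai [BG1, BG2] and Watanabe [Wat] showed that $\pi_{n-3}\mathcal K_n$ has infinite rank. For $n\ge6$, Lobo Fernandes and Muñoz-Echániz [LM] computed the rational homotopy groups in degrees up to about $n$.

Integrals cannot see torsion. The torsion classes we know of come from pseudoisotopy theory and surgery, and lie in degrees that are small compared with $n$. For example, Bustamante and Randal-Williams [BRW] found infinitely generated $p$-torsion in $\pi_{2p-3}B\mathrm{Diff}_\partial(S^1\times D^{n-1})$ when $n$ is even and $2p-3<n/2-2$. For fixed $n$ this concerns finitely many primes.

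We prove the following integral statement. (See Section 3.)

**Theorem.** *For every $n\ge4$, a wedge of spheres with infinitely many spheres in each sufficiently large dimension maps to $\mathcal K_n$, and this map has a stable left inverse. For each $i\ge0$, the group $\bigoplus^\infty\pi_i^s$ is a direct summand of $\pi_m\mathcal K_n$ for all sufficiently large $m$.*

For 2-knots in $\mathbb R^4$, "sufficiently large" means $m\ge 2i+2$. The case $i=0$ already extends Irikura's theorem to even $n$ and to all but finitely many degrees. The result is a lower bound: we do not determine the complementary summands.

The invariant is defined as follows. Given a bundle of solid tori, choose a fibrewise homotopy that pushes every point out through the top. We count planar graphs whose edges are tracks of this homotopy and whose faces wind around the solid torus a prescribed number of times. If the winding numbers are generic, no cycle of the graph can shrink to a point. So there are no hidden or anomalous faces, no symmetries are needed to cancel them, and the count makes sense in stable cohomotopy.

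Several ingredients are borrowed.

- Counting graphs of flow lines is Fukaya's Morse homotopy [Fuk], and directing edges by their adjacent faces is as in [FO]. The one-loop analogue of our count is the parametrized fixed point theory of [GN].
- We use Dold's form of the index [Dol]. Koytcheff [Koy] gave a Pontryagin–Thom version of Bott–Taubes integrals.
- Propagators on infinite cyclic covers appear in [Les, Wat]. Our localization argument follows [KT, Les].
- Our cycles are made of the barbells of [BG1, BG2]. Arranging them by chord diagrams and planetary systems follows the plan of [Yos1].

Sections 1 and 2 contain background and definitions, and Section 3 states the results. Section 4 constructs the cohomotopy classes and Section 5 the cycles. Section 6 proves a counting formula for their pairing, and Section 7 completes the proof.

## 1. Background

### 1.1. Knots and solid tori

Fix $n\ge4$. Let $X=(\mathbb R/\mathbb Z)\times\mathbb R^{n-2}\times\mathbb R$, with coordinates $(\theta,w,z)$, and let $\mathbf z$ be the unit vector in the $z$-direction. Put $X_\Lambda=\{|w|\le\Lambda,\ |z|\le\Lambda\}$. Then $X_1\cong S^1\times D^{n-1}$, and we set $Y=B\mathrm{Diff}_\partial(X_1)$.

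Isotopy extension gives a fibre sequence
$$\mathcal K_n\longrightarrow Y\longrightarrow B\mathrm{Diff}_\partial(D^n),\tag{1.1}$$
whose first map takes the knot exterior (see [LM, §1.4]). Implanting diffeomorphisms in a ball of $X_1$ gives a section of the second map. Placing bundles side by side in the $w$-directions makes $Y$ a connected $E_{n-2}$-space, hence a double loop space. It has the homotopy type of a countable CW complex.

### 1.2. The moduli space of planar graphs

Fix $g\ge2$. A *planar graph* is a connected ribbon graph of genus zero whose vertices have valence at least three and whose faces are numbered $0,\dots,g$. It has no nontrivial automorphism. The oriented face boundaries $f_0,\dots,f_g$ sum to zero, and $f_1,\dots,f_g$ form a basis of its first homology.

Let $\mathcal M$ be the space of planar graphs with positive edge lengths $\ell_e$. A non-loop edge whose length tends to zero is contracted. We use two consequences of Strebel's theorem [Kon1, §2], [Loo].

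- $\mathcal M$ is homeomorphic to $M_{0,g+1}\times\mathbb R_+^{g+1}$. We therefore regard it as an open subset of $\mathbb R^{3g-3}$.
- The boundary circles of face $0$ form the bundle of tangent directions at the $0$-th puncture. This bundle is trivial in genus zero. So we can fix a point $*_G\in G$ depending continuously on $G\in\mathcal M$.

Each planar graph $\Gamma$ gives an open cell $[\Gamma]\subset\mathcal M$. These finitely many cells form a chain complex that computes the Borel–Moore homology of $\mathcal M$. We call its cycles *cellular cycles*.

## 2. Definition

### 2.1. Bundles

A *bundle* $E\to B$ has a finite complex as base and $X$ as fibre, and its structure group consists of the homeomorphisms supported in $X_1$. Thus the subbundles $E_\Lambda$ are defined for $\Lambda\ge1$, and $E$ is a product outside $E_1$. We call $E$ *smooth* if it is a smooth bundle over a closed oriented manifold.

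### 2.2. Directions and holonomy

We direct the edges of a planar graph as follows. An edge between two different faces has the face with the smaller number on its left. An edge with the same face $i$ on both sides is a bridge. We direct it away from the side that meets the smallest face different from $i$. These directions are preserved by contractions. We write $e_-$ and $e_+$ for the initial and terminal vertices of $e$.

**Lemma 2.1.** *Every vertex has an incoming edge and an outgoing edge.*

*Proof.* If the face numbers around the vertex are not all equal, then in cyclic order they increase somewhere and decrease somewhere. If they are all equal to $i$, all edges at the vertex are bridges. The one leading to the smallest face different from $i$ is incoming, and the others are outgoing. ∎

Fix $\mathbf a=(a_0,\dots,a_g)\in\mathbb Z^{g+1}$ with sum zero and with no proper nonempty subset of sum zero. A map from a planar graph to a fibre of $E$ *has holonomy* $\mathbf a$ if $f_i$ represents $a_i\in\pi_1X=\mathbb Z$ for all $i$. An embedded cycle encloses a proper nonempty set of faces. Hence:

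$$\text{every embedded cycle has nonzero holonomy.}\tag{2.1}$$

### 2.3. Configuration space integrals

Let $E$ be smooth. Let $Q$ be the space of pairs $(x,x')$ in a common fibre, together with a homotopy class of paths from $x$ to $x'$ in that fibre. Let $\Delta\subset Q$ consist of the constant paths, and let $\widehat Q$ be the real oriented blow-up along $\Delta$. We will use the Gysin sequence
$$H^i_c(Q)\to H^i_c(\widehat Q)\to H_c^{i-n+1}(\Delta)\tag{2.2}$$
for various subsets of $Q$.

A point of $C_\Gamma$ is a map from the vertices of $\Gamma$ to a fibre of $E$, together with a path class $x_e\in Q$ for each edge, with holonomy $\mathbf a$. By (2.1), the edges with $x_e\in\Delta$ form a forest. So the conditions $x_e\in\Delta$ are mutually transverse, and blowing them up gives a manifold with corners $\widehat C_\Gamma$. Its codimension one faces correspond to the non-loop edges $e$ and are sphere bundles over $C_{\Gamma/e}$.

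Fix smooth nondecreasing functions $\tau,\sigma$ on $[0,\infty)$. We require that $\tau(\ell)=\ell$ near $0$, that $\tau(\ell)\le\min(\ell,1)$, that $\sigma=0$ on $[0,2]$, and that $\sigma\to\infty$. Let $\delta$ be an $n$-form on $\mathbb R^n$ of integral one, supported in the ball of radius $\epsilon<1/(3g)$. On the trivial bundle put
$$\omega_{\rm st}=\int_{\ell=0}^\infty\Big(\frac{x'-x-\sigma(\ell)\mathbf z}{\tau(\ell)}\Big)^*\delta ,$$
where $x'-x$ is computed in the universal cover $\mathbb R^n$ of $X$. This is a closed $(n-1)$-form on $\widehat Q$. It represents a generator of $H^{n-1}(\mathbb R^n\setminus0;\mathbb Z)$ and is supported where $x'-x$ is within $\epsilon$ of the upward ray.

Let $\Xi_\Lambda\subset Q$ be the set where $x$ satisfies $|w|\ge\Lambda$ or $z\ge\Lambda$, or $x'$ satisfies $|w|\ge\Lambda$ or $z\le-\Lambda$. For $\Lambda\ge2$, the restriction of $\omega_{\rm st}$ to $\Xi_\Lambda$ makes sense for every bundle.

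**Definition 2.2.** A *propagator* is a closed $(n-1)$-form $\omega$ on $\widehat Q$ that equals $\omega_{\rm st}$ on some $\Xi_\Lambda$, and whose support over each $E_{\Lambda'}\times_BE_{\Lambda'}$ is compact.

Let $C^*(\Gamma)$ be the cellular cochain complex of $\Gamma$ with coefficients in $\mathbb R^n$. Evaluation on $f_1,\dots,f_g$ gives an exact sequence
$$0\to\mathbb R^n\to C^0(\Gamma)\to C^1(\Gamma)\to(\mathbb R^n)^g\to0.\tag{2.3}$$
An ordering of the edges orients $C^1(\Gamma)$. By (2.3) it orients $C^0(\Gamma)$, and hence $C_\Gamma$. Suppose that $\dim B=(g-1)(n-3)+l$ and that $[\Gamma]$ is an oriented cell of codimension $l$. Put
$$I(\Gamma)=\int_{[\Gamma]\times\widehat C_\Gamma}\ \bigwedge_e\ \varrho(\ell_e)\,d\ell_e\wedge\omega(x_e).$$
Here $\varrho$ is a bump function of integral one, which only serves to fix signs. The result does not depend on the ordering. We extend $I$ linearly.

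**Lemma 2.3.** *The integrals converge. For a cellular cycle $c$, the number $I(c)$ does not depend on the propagator.*

*Proof.* Suppose the integrand is nonzero at a configuration with a vertex outside $E_{\Lambda+1}$. If this vertex has $z<-\Lambda-1$, follow incoming edges from it. Otherwise follow outgoing edges. Each step changes $\theta$ and $w$ by less than $\epsilon$, and moves $z$ towards $E_\Lambda$ by less than $\epsilon$. Within $3g-3$ steps we close up an embedded cycle without leaving $\Xi_\Lambda$. Its holonomy has absolute value less than one, contradicting (2.1). We call this the *trapping argument*. It shows that the integrand has compact support.

Let $\omega$ and $\omega'$ both be standard on $\Xi_\Lambda$. Let $Q^\circ$ be the part of $Q\setminus\Xi_{\Lambda+1}$ lying over $E_{\Lambda+3}$. Projection to $x'$ makes $Q^\circ$ a bundle whose fibre has a half-open interval as a factor. Thus $H_c^*(Q^\circ)=0$. Also $H^0_c(\Delta\cap Q^\circ)=0$. By (2.2), over $E_{\Lambda+3}$ we have $\omega'-\omega=d\xi$, with $\xi$ compactly supported and zero on $\Xi_{\Lambda+1}$.

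Apply Stokes' theorem to the integrand built from $\omega+d(t\xi)$, $t\in[0,1]$. It has compact support by the trapping argument. The integral of a propagator over a fibre of $\widehat Q\to Q$ above $\Delta$ is constant, and so equals that of $\omega_{\rm st}$. Contracting $e$ removes an acyclic summand from $C^*(\Gamma)$. Hence, up to a universal sign, the face of $e$ contributes its incidence number in $\partial[\Gamma]$ times the integral for $\Gamma/e$. These contributions add up to zero because $\partial c=0$. ∎

## 3. Main Result

Let $\mathcal D_n$ consist of the positive multiples of $n-3$ and all integers $k\ge2(n-3)^2$. Put
$$\mathbb W_n=\bigvee_{k\in\mathcal D_n}\ \bigvee_{\lambda=1}^\infty S^k .$$

**Theorem 3.1.** *For every $n\ge4$ there are a map $\mathbb W_n\to\mathcal K_n$ and a stable map $\Sigma^\infty\mathcal K_n\to\Sigma^\infty\mathbb W_n$ whose composite is a stable equivalence.*

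**Corollary 3.2.** *Let $k\in\mathcal D_n$, and let $i=0$ or $0<i\le k-2$. Then $\bigoplus^\infty\pi_i^s$ is a direct summand of $\pi_{k+i}$ of each of the spaces*
$$\mathcal K_n,\qquad B\mathrm{Diff}_\partial(S^1\times D^{n-1}),\qquad B\mathrm{Homeo}_\partial(S^1\times D^{n-1}).$$

**Corollary 3.3.** *For each $n\ge4$, every finite abelian group embeds in all but finitely many homotopy groups of $\mathcal K_n$.*

## 4. Construction of the cocycles

### 4.1. Flow graphs

The space of maps $X_1\to X_1$ that are the identity on the boundary is contractible, because $X_1\simeq S^1$ and $H^0(X_1,\partial)=H^1(X_1,\partial)=0$. Hence the following data form a contractible space:

- fibre maps $\mathsf p:E_1\to B\times X_1$ and $\mathsf q:B\times X_1\to E_1$ relative to the boundary;
- a fibre homotopy $h_\ell$, $0\le\ell\le2$, relative to the boundary, with $h_\ell=\mathrm{id}$ for $\ell\le1$ and $h_2=\mathsf{qp}$.

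Extend these maps by the identity outside $E_1$, and put
$$h_\ell(x)=\mathsf q\big(\mathsf p(x)+\sigma(\ell)\mathbf z\big)\qquad(\ell\ge2).$$

A *flow graph* is a triple $(b,G,x)$, where $G\in\mathcal M$ and $x$ maps the vertices of $G$ to $E_b$, such that
$$h_{\ell_e}(x(e_-))=x(e_+)\quad\text{for all edges } e .$$
The tracks of $h$ extend $x$ to a map $G\to E_b$, and we require this map to have holonomy $\mathbf a$. Let $Z$ be the space of flow graphs.

**Lemma 4.1.** *All vertices of a flow graph lie in $E_1$. The space $Z$ is compact, and for given $g$ it is empty for all but finitely many $\mathbf a$.*

*Proof.* A track starting above or beside $E_1$ is vertical, and so is a track ending below $E_1$. Thus the trapping argument gives the first claim. It follows that $\sigma(\ell_e)\le2$ for all $e$. By (2.1), every cycle contains an edge of length greater than one. These two conditions confine $G$ to a compact subset of $\mathcal M$. The equations are preserved under limits and contractions, so $Z$ is compact. Finally, the tracks have bounded $\theta$-displacement, which bounds the $a_i$. ∎

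We define $\vartheta:Z\to S^1$ to be the $\theta$-coordinate of $\mathsf p(x(*_G))$.

### 4.2. The index

The number of unknowns in the equations for $Z$ jumps when an edge is contracted. To deal with this, we rewrite them as a fixed point problem on a family of convex sets.

*Flat coordinates.* Embed $X$ as an open subset of $\mathbb R^n$ so that the rotations of the circle extend to linear rotations. Consider embeddings $J:\{|w|\le5,\ z\le5\}\to X$ that are the identity for $z\le-5$. They form a contractible space, by the homotopy $J(x-t\mathbf z)+t\mathbf z$, $0\le t\le10$. So we may choose such an embedding $J$ on the fibres of $E$, uniquely up to homotopy. Choose $L$ greater than one plus the diameter of $J(E_2)$.

*Convex sets.* For $G\in\mathcal M$ put
$$K_G=\{\xi\in C^0(G):|d\xi(e)|\le L\ell_e\text{ for all }e\}.$$
Let $K$ be their union, topologized by convergence of the values at the vertices. Sending $x$ to $J\circ x$ embeds $Z$ in $B\times K$.

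Fix $G_0\in\mathcal M$. A nearby graph $G$ is obtained by expanding the vertices of $G_0$ into short trees. Three half-edges at a vertex of $G_0$ have a median vertex in $G$, and every vertex of $G$ is such a median. Evaluation at all these medians is a linear injection of $C^0(G)$ into a fixed Euclidean space. Multiply finitely many such injections by a partition of unity and take their direct sum. Over a neighbourhood of the image of $Z$ in $\mathcal M$ we obtain linear injections
$$\iota_G:C^0(G)\to\mathbb R^N$$
that are continuous on $K$.

The closed convex sets $\iota_G(K_G)$ depend continuously on $G$. Indeed, a limit of points of these sets lies in the limiting set. Conversely, any $\xi\in K_{G_0}$, slightly scaled down, pulls back to a point of $K_G$ for $G$ near $G_0$. Hence nearest point projection gives maps $\mathsf r_G:\mathbb R^N\to K_G$, jointly continuous, with $\mathsf r_G\iota_G=\mathrm{id}$ on $K_G$.

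*The equations.* On a small neighbourhood $W$ of $Z$ in $B\times K$, the map $x=J^{-1}\xi$ is defined. So is the error cochain
$$y(e)=\xi(e_+)-J\big(h_{\ell_e}x(e_-)\big),$$
and its zero set is $Z$. For $\ell_e\le1$ we have $y(e)=d\xi(e)$, so $|y(e)|\le L\ell_e$. Therefore the class $[y]\in(\mathbb R^n)^g$ is continuous on $W$.

Write $y=d\eta+y^h$, where $(y^h(e)/\ell_e)_e$ is a cycle and $\eta$ has mean zero. Means are taken over the metric graph, after linear extension along the edges. The cycle is obtained from $[y]$ by inverting the matrix $\big(\sum_e\ell_ef_i(e)f_j(e)\big)_{1\le i,j\le g}$. This matrix is continuous and positive definite on $\mathcal M$. Thus $d\eta(e)=O(\ell_e)$, and $\iota_G\eta$ is continuous on $W$.

For $o\in\mathbb R^n$ and $\zeta\in\mathbb R^N$, let $\xi=\mathsf r_G\zeta$ and let $\bar\xi$ be its mean. Define
$$\Phi(b,G,o,\zeta)=\big(\zeta-\iota_G(\xi-\eta-\bar\xi+o),\ [y]\big)\in\mathbb R^N\times\mathbb R^{gn}$$
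on the open set where $(b,G,\xi)\in W$.

The zero set of $\Phi$ is a copy of $Z$. To see this, suppose $[y]=0$ and put $\xi'=\xi-\eta-\bar\xi+o$. Then $d\xi'(e)=J(h_{\ell_e}x(e_-))-J(x(e_-))$, so $\xi'\in K_G$. The first equation now gives $\xi=\mathsf r_G\iota_G\xi'=\xi'$. This means that $\eta=0$ and $o=\bar\xi$, so $y=0$. The converse is clear.

The domain of $\Phi$ is open in $B\times\mathbb R^{3g-3+n+N}$, and its zero set is compact. Extend $\vartheta$ to a neighbourhood of the zero set. The Pontryagin–Thom collapse of $\Phi$, together with the map $(G,\vartheta)$, is a stable map
$$\mathrm{ind}_{\mathbf a}(E):\Sigma^\infty B_+\longrightarrow\Sigma^{(g-1)(n-3)}\Sigma^\infty(\mathcal M\times S^1)_+ .$$
The shift is $gn-(3g-3+n)=(g-1)(n-3)$.

The homotopy class of this map does not change when $W$ is shrunk. Different choices of $h$, $J$ and $L$ are joined by homotopies. Two choices $\iota,\iota'$ are joined, after suspension, by $(\iota\cos t,\iota'\sin t)$. So $\mathrm{ind}_{\mathbf a}(E)$ depends only on the isomorphism class of $E$, and it is natural under pullback.

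### 4.3. Three properties

**Lemma 4.2.** *The index is additive when bundles are placed side by side. It vanishes on bundles implanted in a small ball.*

*Proof.* For two bundles supported in $\{w_1<0\}$ and $\{w_1>0\}$, choose $\mathsf p,\mathsf q,h$ separately in the two halves. Then $h$ preserves both halves. Since graphs are connected, $Z$ is the disjoint union of the two spaces of flow graphs. Near each part only the restriction of $J$ to one half matters, and such embeddings again form a contractible space. Hence the indices add.

For a bundle supported in a ball of $\theta$-width less than $1/(3g)$, choose $\mathsf p,\mathsf q$ and the homotopy to $\mathsf{qp}$ supported in that ball. Every track then has $\theta$-displacement less than $1/(3g)$, so $Z$ is empty by (2.1). ∎

Let $E$ be smooth with $\dim B=(g-1)(n-3)+l$. Write $[Z]\in H_l(\mathcal M\times S^1)$ for the image of $[B]$ under the index. Let $E^{\rm rot}\to B\times S^1$ be the bundle $E\times S^1$, with its trivialization outside $E_1$ rotated by $\phi\in S^1$.

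**Lemma 4.3.** *Up to sign, the class $[Z]$ of $E^{\rm rot}$ is the image of $[Z]\times[S^1]$ under the rotation action $(\mathcal M\times S^1)\times S^1\to\mathcal M\times S^1$.*

*Proof.* Rotate all the choices by $\phi$. The space of flow graphs becomes $Z\times S^1$, and $\vartheta$ becomes $\vartheta+\phi$. The map $\Phi$ changes by linear automorphisms of its source and target. These depend continuously on $\phi$ and preserve orientations, so they do not affect the Thom classes. ∎

**Proposition 4.4.** *Let $E$ be smooth with $\dim B=(g-1)(n-3)+l$, and let $\epsilon$ be sufficiently small. For every cellular cycle $c$ of codimension $l$, the intersection number of $c$ with the image of $[Z]$ in $H_l(\mathcal M)$ is $\pm I(c)$. The sign does not depend on $c$.*

*Proof.* Take $h$ and $J$ smooth. Choose a fibrewise metric that is induced by $J$ on $E_3$ and is standard outside $E_4$. Choose a Thom form $\delta_E$ of the vertical tangent bundle, supported on vectors shorter than $\epsilon$. We take it to be $\delta$ in the coordinates $J$ on $E_3$, and $\delta$ in the standard coordinates outside $E_4$. Near the graph of $h$ in $(0,\infty)\times Q$ put
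$$\Theta=\big(\tau(\ell)^{-1}\exp^{-1}_{h_\ell x}x'\big)^*\delta_E,$$
and extend by zero.

The form $\omega_h=\int_\ell\Theta$ is a propagator. It is closed off $\Delta$ and standard on $\Xi_5$. The contribution of small $\ell$ is an integral of $\delta_E$ along rays, so it extends smoothly to the blow-up.

Consider the configurations at which all $\Theta(\ell_e,x_e)$ are nonzero. For small $\epsilon$ they lie in $E_{3/2}$, by the trapping argument. As in Lemma 4.1 they then lie in a fixed compact set. So for small $\epsilon$ they lie in any prescribed neighbourhood of $Z$. By Lemma 2.3, we may compute $I(c)$ with $\omega_h$:
$$I(c)=\pm\sum_\Gamma c_\Gamma\int_{[\Gamma]\times C_\Gamma}\bigwedge_e\big(y(e)/\tau(\ell_e)\big)^*\delta.\tag{4.1}$$

Let $\mathfrak u\in H_c^{N+gn}(B\times\mathcal M\times\mathbb R^{n+N})$ be the pullback under $\Phi$ of the orientation class at the origin. Up to sign, the intersection number is $\langle\mathfrak u,[B]\times c\times[\mathbb R^{n+N}]\rangle$.

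Put $d=3g-3-l$. Let $\mathcal M'$ be the space of metric planar graphs whose edges are labelled injectively by $\{1,\dots,d\}$. It maps properly to $\mathcal M$. Summing over all labellings lifts $c$ to a cycle $c'$ whose image is $d!\,c$.

Over $\mathcal M'$ we can replace $y(e)$ by $y(e)-\tau(\ell_e)\kappa_i$, where $i$ is the label of $e$ and $\kappa_1,\dots,\kappa_d\in\mathbb R^n$ are shorter than $\epsilon$. This perturbation is continuous under contraction and does not change the pullback of $\mathfrak u$. As before, the zeros of the perturbed $\Phi$ are the solutions of the equations $y(e)/\tau(\ell_e)=\kappa_i$.

Apply Sard's theorem on each cell. For almost every $\kappa$ there are no solutions on cells with fewer than $d$ edges, and the solutions on cells with $d$ edges are nondegenerate. At such a solution $\xi$ is interior to $K_G$, so nearby $\mathsf r_G$ is a linear projection. Moreover $y\mapsto(\eta,[y])$ is the isomorphism given by a splitting of (2.3). Hence the local degree of $\Phi$ is the sign of the Jacobian of $y$, with the orientations of Section 2.3 and up to a universal sign.

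So $d!$ times the intersection number is the signed count of solutions on $c'$. Averaging this count over $\kappa$ with respect to $\delta^{\otimes d}$ gives $d!$ times (4.1). ∎

## 5. Construction of the cycles

### 5.1. Blocks

Let $F$ be $S^1\times S^{n-2}$ minus an open disc. Let $A$ and $S$ be a circle and an $(n-2)$-sphere generating its reduced homology. Choose dual closed forms $\alpha$ and $\beta$ supported in the interior of $F$, and put $\mu=\alpha\wedge\beta$. Then $\int_F\mu=\pm1$. We have $\alpha^2=0$, and $\beta^2=0$ because $2(n-2)>n-1$.

Let $D\subset\mathbb R^{n-1}$ be the disc of radius $5$. Choose based loops $\gamma_u:[0,1]\to S^{n-2}$, $u\in S^{n-3}$, that define a degree one map $S^{n-3}\wedge S^1\to S^{n-2}$. We take them constant outside $[\frac14,\frac34]$, and constant for the base point $u_0$.

In each level $D\times\{t\}$, replace the discs of radius $\frac14$ about $0$ and about $\gamma_u(t)$ by copies $F_+$ and $F_-$ of $F$, glued in by translations. This gives a smooth bundle $\mathcal R\to S^{n-3}$ with fibre
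$$R=(F_+\natural F_-)\times[0,1].$$
We call it a *block*, and we call $F_\pm$ its *handles*. Outside the handles it is the barbell family of [BG2].

Remove collars from $R$ to get $R^1\subset R^2\subset R^3\subset R$, each in the interior of the next. We arrange that $R^1$ contains in its interior the part with radius at most $3$ and $\frac14\le t\le\frac34$. The bundle $\mathcal R$ is a product outside $R^1$.

The forms $1,\alpha_\pm,\beta_\pm$, pulled back from the handles, are defined on all of $\mathcal R$. They give a basis of $H^*(R)$. A form in several variables is *basic* in a variable $x\in\mathcal R$ if it is a sum of products of these five forms in $x$ with forms in the other variables, independent of $u$.

### 5.2. Necklaces

Let $L_r$, $r\ge1$, be the chord diagram consisting of a cycle with vertices $1,\dots,2r$ and the chords $\{i,2r+1-i\}$. It is a bridgeless trivalent graph. Drawn with its chords inside the cycle, it has $r+1$ inner faces in a row and one outer face.

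Let $\rho\in H^1(L_r;\mathbb Z)$ be nonzero on embedded cycles. Represent it by a cocycle that vanishes on the chords and takes the value $m_i$ on the edge from $i$ to $i+1$, with indices modulo $2r$. Take one block for each chord, and name its handles $F_i$ after the ends of the chord.

**Lemma 5.1.** *These blocks embed disjointly in any solid torus $T=S^1\times D^{n-1}\subset X$, and lift to $\mathbb R^n$, with the following property. Between distinct lifts of blocks, a circle $A_i$ and a sphere $S_{i'}$ have linking number zero, except that $A_i$ links the $m_i$-th translate of $S_{i+1}$ once.*

*Proof.* First embed the blocks in disjoint small balls, and choose lifts. The manifold $F$ is $S^{n-2}\times[-1,1]$ with a 1-handle attached. Thus $A_i$ runs once over a 1-handle of its block that misses all the spheres.

By Alexander duality, the ball containing $F_{i+1}$ contains a circle, disjoint from the block, that links $S_{i+1}$ once and the other sphere not at all. Reroute the 1-handle of $F_i$ so that it runs along an arc to this circle, goes around it, and returns. Choose the arc so that its lift ends at the $m_i$-th translate. All arcs can be made disjoint by general position. Each rerouting changes exactly the required linking number. ∎

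If $F_i$ and $F_{i+1}$ lie in the same block, then $m_i\ne0$, so the exceptional linking is indeed between distinct lifts. We call this arrangement of blocks the *necklace* of $(L_r,\rho)$.

### 5.3. Planetary systems of necklaces

Fix $r\ge1$ and $s\ge0$. Put $\Gamma_0=L_r$ and $\Gamma_1=\dots=\Gamma_s=L_1$. Let
$$H=\bigoplus_jH_1(\Gamma_j),$$
a free abelian group of rank $g=r+2s+1$. Let $\rho:H\to\mathbb Z$ be nonzero on embedded cycles.

Put the necklace of $(\Gamma_j,\rho)$ in a thin solid torus $T_j$ around the core of $X_1$. Keep $T_0$ fixed. For $j\ge1$, translate $T_j$ by $d_j\mathbf n_j$ with $\mathbf n_j\in S^{n-2}\subset\mathbb R^{n-1}$, and rotate it by $\phi_j\in S^1$. The radii $0<d_1<\dots<d_s<\frac12$ are chosen so that the tori stay disjoint. These positions are parametrized by
$$P=(S^{n-2}\times S^1)^s.$$

Now replace each of the $r+s$ blocks $R_c$ by a copy of $\mathcal R$ with its own parameter $u_c$. We get a smooth bundle
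$$E(\rho)\to B=(S^{n-3})^{r+s}\times P,\qquad\dim B=(g-1)(n-3)+2s .$$

## 6. Lemmas for the pairing of cocycles and cycles

For two blocks $R_c$ and $R_{c'}$, the points of $Q$ with $x\in R_c$ and $x'\in R_{c'}$ form a covering space of the set of such pairs. We call its components *pieces*. For $c=c'$, the piece containing the diagonal is *local*. Apart from the other parameters, its blow-up is the blow-up $\widehat V$ of $\mathcal R\times_{S^{n-3}}\mathcal R$ along the diagonal.

**Lemma 6.1 (Normalizing lemma).** *The bundle $E(\rho)$ has a propagator $\omega$ with the following properties.*

1. *On the local piece of $R_c$, the form $\omega$ is pulled back from $\widehat V$.*
2. *Outside the parts $R^3\times R^3$ of the local pieces, $\omega$ is independent of the parameters $u_c$. That is, it is basic in each variable lying in some $R^1_c$, and it is pulled back from the family $u=u_0$ in the others.*
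3. *On a non-local piece of two blocks in the same torus, $\omega$ is the sum of the forms $\pm\mathrm{lk}(A_i,S_{i'})\,\alpha_i\wedge\beta_{i'}$, where $i$ belongs to one block and $i'$ to the other.*
4. *On a piece of two blocks in different tori, $\omega$ is pulled back from a compactly supported form on an infinite cyclic cover of $P$. Let $\varpi$ be its pushforward to $P$. If the tori are $T_0$ and $T_j$, then $\varpi$ represents an integral generator of the top cohomology of the $j$-th factor of $P$.*

*Proof.* We first work on the trivial bundle $P\times X$, where all $u_c=u_0$, starting from $\omega_{\rm st}$.

On pieces within one torus, $\omega_{\rm st}$ is independent of $P$ by translation invariance. On the non-local ones, the Künneth theorem shows that it is cohomologous to the form in (3).

For blocks in different tori, contract the lifted blocks to points inside the lifted tori. This shows that $\omega_{\rm st}$ is cohomologous, with compact supports, to a form as in (4). For $T_0$ and $T_j$, the difference of the two points sweeps out a cylinder $S^{n-2}\times\mathbb R$ that meets the upward ray once. This gives the claim about $\varpi$.

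The pieces are disjoint closed sets. So by subtracting an exact form supported near the non-local pieces, we obtain a propagator $\omega_0$ satisfying (3) and (4). It is unchanged on the local pieces.

Let $\Pi$ be the projection of $\Omega^*(R^2)$ onto the span of $1,\alpha_\pm,\beta_\pm$ given by integration over the dual cycles. By Hodge theory there is a continuous operator $\mathsf H$ with $1-\Pi=d\mathsf H+\mathsf Hd$. Replacing $\mathsf H$ by $\mathsf H(1-\Pi)$, we may assume that $\mathsf H\Pi=0$.

For each lift of each block choose two cutoff functions. The function $\varphi$ equals $1$ near $R^1$ and is supported in the interior of $R^2$. The function $\psi$ equals $0$ near $R^2$ and $1$ outside $R^3$. Summing over all lifts, put
$$\omega_1=\omega_0-d\sum\varphi(x)\psi(x')\,\mathsf H^x\omega_0,\qquad
\omega_2=\omega_1-d\sum\psi(x)\varphi(x')\,\mathsf H^{x'}\omega_1 .$$
The superscript is the variable in which $\mathsf H$ acts. The corrections avoid $\Delta$ and $\Xi_2$, so $\omega_2$ is a propagator. They vanish on the non-local pieces because $\mathsf H\Pi=0$. On the local pieces they are independent of $P$.

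If $x\in R^1$ and $x'$ lies outside the same lift of $R^3$, then $\omega_2=\omega_1=\Pi^x\omega_0$. In the symmetric case $\omega_2=\Pi^{x'}\omega_1$. Thus $\omega_2$ defines a closed form for $E(\rho)$ outside the local parts $R^3\times R^3$, and it satisfies (2).

It remains to extend this form over each $\widehat V$. The obstruction lies in $H^n_c$ of the part of $\widehat V$ over the interior of $R\times R$. It vanishes on the fibre over $u_0$, where $\omega_2$ is an extension. By the Wang sequence it therefore comes from $H^3_c$ of that fibre. Now $H^j_c(\operatorname{int}R)\cong H_{n-j}(R)=0$ for $j\le1$. So $H^3_c(\operatorname{int}R\times\operatorname{int}R)=0$ and $H_c^{4-n}(\operatorname{int}R)=0$. By (2.2), the group $H^3_c$ of the fibre is zero, and the extension exists. ∎

**Lemma 6.2 (Linking lemma).** *For this propagator,*
$$\int_{\widehat V}\omega\wedge\mu_+(x)\wedge\mu_-(x')=\pm1 .$$
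*The same holds with $x$ and $x'$ exchanged in $\mu_+$ and $\mu_-$.*

*Proof.* We construct a primitive $\nu$ of $\pm\mu_-$ on $\mathcal R$. Consider the map to $S^{n-2}$ that sends $(u,p,t)$ to the direction of $p-\gamma_u(t)$ for $|p|\le2$, and interpolates to the direction of $p$ for $|p|\ge3$. Outside the handles, let $\nu$ be the pullback of the unit volume form. Extend $\nu$ over $F_+\times[0,1]$ by using a map from $F_+$ to the disc that it replaced. Extend it over $F_-\times[0,1]$ by a primitive of $\pm\mu_-$ pulled back from $F_-$. This is possible because $\nu$ has integral $\pm1$ on $\partial F_-$.

Outside $R^1$ the form $\nu$ is independent of $u$. For each point of $F_+$, its integral over $S^{n-3}\times[0,1]$ is the degree of $\gamma$, up to sign. Hence $\int_{\mathcal R}\mu_+\wedge\nu=\pm1$.

Let $\varphi$ be a function on $R$ that equals $1$ near $R^3$ and $0$ near $\partial R$. Apply Stokes' theorem to
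$$\varphi(x)\varphi(x')\ \omega\wedge\mu_+(x)\wedge\nu(x').$$
The diagonal face gives $\pm\int_{\mathcal R}\mu_+\wedge\nu$. The term containing $d\nu$ gives the integral in the statement. In both cases the cutoff is harmless, since by Lemma 6.1(2) the integrands vanish where it differs from $1$.

Two terms remain. The term containing $d\varphi(x')$ has no component in the $u$-directions, because there $\omega$ is basic in $x$ and $\nu(x')$ is independent of $u$. So it vanishes. In the term containing $d\varphi(x)$, the form $d\varphi\wedge\mu_+$ has top degree in $x$, so $\omega$ must have degree $n-1$ in the remaining variables. For $x'\in R^1$ this is impossible, as basic forms have degree at most $n-2$ in $x'$. For $x'\notin R^1$ everything is independent of $u$. So this term vanishes too. The exchanged case is symmetric. ∎

A *bridged graph* is a connected graph obtained from $\Gamma_0\sqcup\dots\sqcup\Gamma_s$ by adding $s$ edges between existing vertices. The added edges are bridges, so its first homology is $H$.

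**Proposition 6.3 (Counting formula).** *Let $[\Gamma]$ have codimension $2s$. For $E(\rho)$ and the propagator of Lemma 6.1, $I(\Gamma)$ is a sum over the identifications of $\Gamma$ with a bridged graph under which $\rho(f_i)=a_i$ for all $i$. Each identification contributes*
$$\pm\int_P\ \bigwedge_{\rm bridges}\varpi .$$

*Proof.* The graph $\Gamma$ has $2(g-1)-2s=2(r+s)$ vertices, which is twice the number of blocks.

Take a configuration at which no edge lies in the local piece of $R_c$. Choose a nonzero vector in the $u_c$-direction. At the vertices lying in $R_c$, lift it so that the lift is the product lift on the handles and outside $R^1$. By Lemma 6.1(2), the resulting vector contracts to zero with every $\omega(x_e)$. So the integrand vanishes at this configuration.

Hence, where the integrand is nonzero, each block has a local edge. By (2.1), a local edge is not a loop, and two local edges do not join the same pair of vertices. So each block contains exactly two vertices and exactly one local edge, and there are no other vertices. All other edges carry the forms of Lemma 6.1(3) and (4).

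Expand these forms and integrate over the factor $\widehat V$ of one block, which has dimension $3n-3$. The local edge contributes degree $n-1$. So the forms $\alpha_i,\beta_i$ at the two vertices must have total degree $2n-2$. A nonzero product of them at one vertex has degree at most $n-1$, with equality only for $\pm\mu_i$. Thus each vertex carries exactly one $\alpha_i$ and one $\beta_i$, with the same index $i$.

By Lemma 5.1, an edge carrying $\alpha_i$ at one end carries $\beta_{i+1}$ at the other, and its path class is determined by $m_i$. So the set of indices occurring in a necklace is closed under $i\mapsto i+1$. Every index therefore occurs, and by counting it occurs once. Thus the local edges and the edges of type (3) form $\Gamma_0\sqcup\dots\sqcup\Gamma_s$, with holonomy $\rho$.

Since $\Gamma$ is connected and has first Betti number $g$, the remaining edges are $s$ bridges. Their path classes do not affect the holonomy, and summing over them gives the forms $\varpi$. Each factor $\widehat V$ contributes $\pm1$ by Lemma 6.2, and each linking number is $\pm1$. ∎

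## 7. Proof of Main Result

### Proof of Theorem 3.1

*Step 1: the parameters.* For each $k\in\mathcal D_n$ fix integers $r,s,\varepsilon$ with
$$k=(r+2s)(n-3)+2s+\varepsilon,\qquad\varepsilon\in\{0,1\},\qquad r\ge\max(1,2s).$$
To find them, let $2s+\varepsilon$ be the remainder of $k$ modulo $n-3$. If $k$ is a multiple of $n-3$, then $s=0$ and $r\ge1$. If $k\ge2(n-3)^2$, then $r\ge2(n-3)-2s>2s$. Put $g=r+2s+1$.

*Step 2: the holonomies.* Taking every other inner face, choose $s$ faces of $\Gamma_0$ with no vertices in common. Draw $\Gamma_j$ inside the $j$-th of these faces, and join that face to the outer face of $\Gamma_j$ by a bridge. We call a ribbon graph obtained in this way *standard*. All standard graphs have the same face classes, which we number $f_0,\dots,f_g\in H$.

For $\lambda\ge1$ define
$$\rho_\lambda:H\to\mathbb Z,\qquad\rho_\lambda(f_i)=\lambda M^{i-1}\quad(1\le i\le g).$$
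Here $M$ is so large that $\rho_1$ is injective on the finite set of cycles whose coefficients on the edges are $0$ or $\pm1$. Put $\mathbf a_\lambda=(\rho_\lambda(f_i))_i$. Every sum over a proper nonempty set of faces is a nonzero cycle of this kind. So $\mathbf a_\lambda$ satisfies the condition of Section 2.2, and $\rho_\lambda$ is nonzero on embedded cycles.

We compute $I$ for the bundle $E(\rho_\lambda)$ and the holonomy $\mathbf a_{\lambda'}$. By Proposition 6.3, we must find the planar ribbon structures on bridged graphs whose faces have the values $\mathbf a_{\lambda'}$ under $\rho_\lambda$. The faces generate $H$, so there are none unless $\lambda'=\lambda$.

If $\lambda'=\lambda$, then by the choice of $M$ the face classes are $f_0,\dots,f_g$. Their nonzero projections to $H_1(\Gamma_j)$ are the faces of $\Gamma_j$. These faces are embedded cycles, because $\Gamma_j$ is bridgeless and trivalent. So their classes determine them, and hence determine the ribbon structure of $\Gamma_j$. A bridge lies in a face whose class projects nontrivially to both of the graphs that it joins. This forces the graph to be standard.

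Planar graphs have no automorphisms, so each standard graph is counted once. By Lemma 6.1(4) its weight is $\pm1$. We conclude that
$$I(\Gamma)=\begin{cases}\pm1&\text{if }\lambda'=\lambda\text{ and }\Gamma\text{ is standard with all bridges ending at vertices},\\ 0&\text{otherwise.}\end{cases}$$

*Step 3: the homology class.* Give all edges of the $\Gamma_j$ and all bridges length one, and let the $2s$ ends of the bridges move freely around their faces. This defines a torus $\mathbb T=(S^1)^{2s}\to\mathcal M$. It meets each cell with $I(\Gamma)\neq0$ once and transversely. It meets no other cell of codimension $2s$ or more.

By Proposition 4.4, $I$ vanishes on cellular boundaries. Consider a standard graph in which exactly one end of a bridge is interior to an edge. The boundary of its cell contains exactly two cells on which $I$ is nonzero, obtained by sliding that end either way. This fixes all the relative signs. So $I$ agrees up to one overall sign with intersection with $\mathbb T$. By Proposition 4.4 and Poincaré duality, the image of $[Z]$ in $H_{2s}(\mathcal M;\mathbb Q)$ is $\pm[\mathbb T]$ if $\lambda'=\lambda$, and zero otherwise.

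Let $y_j,y_j'$ be the punctures in the two inner faces of $\Gamma_j$, and let $x_j$ be the puncture in the face containing the $j$-th bridge. Let $o,o'$ be punctures in two faces of $\Gamma_0$ not among the $s$ chosen ones. The circle factors of $\mathbb T$ are the Dehn twists about curves enclosing $\{y_j,y_j'\}$ and $\{x_j,y_j,y_j'\}$.

For four punctures, consider the argument of the cross-ratio
$$[p_1,p_2\,|\,p_3,p_4]=\frac{(p_1-p_2)(p_3-p_4)}{(p_1-p_3)(p_2-p_4)}.$$
It has degree $\pm1$ along the twist about a curve separating $\{p_1,p_2\}$ from $\{p_3,p_4\}$. It has degree $0$ if one side of the curve contains at most one of the four punctures. Therefore the arguments of $[y_j,y_j'\,|\,x_j,o]$ and $[x_j,y_j\,|\,o,o']$, for $1\le j\le s$, define a map
$$\chi:\mathcal M\to(S^1)^{2s}$$
of degree $\pm1$ on $\mathbb T$. For $s=0$ both tori are points.

*Step 4: the cohomotopy classes.* Compose $\mathrm{ind}_{\mathbf a_\lambda}$ with $\chi$ if $\varepsilon=0$, and with $\chi\times\mathrm{id}_{S^1}$ if $\varepsilon=1$. Then collapse the target torus onto its top cell. We obtain a natural and additive class
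$$\mathrm{ind}_{k,\lambda}(E)\in\pi_s^k(B).$$
Let $E_{k,\lambda}$ be $E(\rho_\lambda)$ if $\varepsilon=0$, and $E(\rho_\lambda)^{\rm rot}$ if $\varepsilon=1$. Its base is a product of spheres of total dimension $k$. By Step 3 and Lemma 4.3,
$$\deg\mathrm{ind}_{k,\lambda'}(E_{k,\lambda})=\begin{cases}\pm1&\lambda'=\lambda,\\0&\lambda'\ne\lambda.\end{cases}\tag{7.1}$$

*Step 5: the spheres.* The space $Y$ is a double loop space, and a product of spheres splits after suspension. So the classifying map of $E_{k,\lambda}$ is a sum of maps of two kinds. One summand factors through the top cell $S^k$, and the others factor through spheres of lower dimension. The latter have degree zero. By Lemma 4.2, the resulting element of $\pi_kY$ still satisfies (7.1).

Subtract from this element its image in $\pi_kB\mathrm{Diff}_\partial(D^n)$, implanted in a small ball. By Lemma 4.2 the degrees do not change. By (1.1) the difference comes from $\pi_k\mathcal K_n$. These elements, for all $k$ and $\lambda$, define the map $\mathbb W_n\to\mathcal K_n$.

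*Step 6: the retraction.* For a given bundle, $\mathrm{ind}_{k,\lambda}(E)$ vanishes for $k>\dim B$. For each $k$ it vanishes for all but finitely many $\lambda$, by Lemma 4.1. So these classes combine into a stable map $\Sigma^\infty B\to\Sigma^\infty\mathbb W_n$, natural up to homotopy.

Exhaust $Y$ by finite complexes. By the Milnor sequence, these maps come from a stable map $\Sigma^\infty Y\to\Sigma^\infty\mathbb W_n$, which we restrict to $\mathcal K_n$. By (7.1), the composite self-map of $\Sigma^\infty\mathbb W_n$ is an isomorphism on integral homology. Hence it is an equivalence. ∎

### Proof of Corollary 3.2

Put $m=k+i$. The classes $\mathrm{ind}_{k,\lambda}$ are defined for topological bundles and are additive. So we have homomorphisms
$$\bigoplus_\lambda\pi_m(S^k)\to\pi_m\mathcal K_n\to\pi_mY\to\pi_mB\mathrm{Homeo}_\partial(X_1)\to\bigoplus_\lambda\pi_i^s .$$
By (7.1) and naturality, the composite is stabilization on each summand, up to sign. For $i=0$ or $i\le k-2$ this is an isomorphism, by the Freudenthal theorem. Hence the first group splits off each of the three middle groups. ∎

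### Proof of Corollary 3.3

The group $\pi_{4j-1}^s$ contains a cyclic subgroup whose order is divisible by the denominator of $B_{2j}/4j$, where $B_{2j}$ is the Bernoulli number [Ada]. Every positive integer divides one of these denominators. So every finite abelian group embeds in $\bigoplus^\infty\pi_i^s$ for some $i$. Now apply Corollary 3.2. ∎
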